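\documentclass[a4paper,11pt,oneside]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\SOSp}{{\rm SOSp}}
\newcommand{\rmU}{{\rm U}}
\newcommand{\Var}{{\rm Var}\,}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Two-Dimensional Thermal Metal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Disordered superconductors of symmetry class D are predicted to have a metallic phase in two dimensions. We prove this, at every coupling, for the lattice sigma model with values in the Riemannian symmetric superspace $\SOSp(2|2)/\rmU(1|1)$ and for the corresponding quantum network: the mean conductance of an annulus tends to infinity with its size, in the Ces\`aro sense. On an arbitrary graph the mean conductance is at least an explicit multiple of the one given by Ohm's law. The proofs rest on an exact reduction of both models to a random walk in a Dirichlet environment.
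\end{abstract}

\section{Introduction}

Riemannian symmetric superspaces were introduced by Zirnbauer \cite{Zirnbauer} as the targets of the sigma models of disordered conductors, and Goertsches \cite{Goertsches} developed their Riemannian geometry. The basic question about such a model is whether its conductance grows or decays with the size of the sample. In two dimensions the answer is expected to depend on the curvature of the target.

One family stands out among the examples of \cite{Goertsches}, because the metric on its reduced manifold is definite: the spaces $\SOSp(2n|2m)/\rmU(n|m)$. They belong to symmetry class D. For this class Senthil and Fisher \cite{SF}, Read and Green \cite{RG} and Bocquet, Serban and Zirnbauer \cite{BSZ} predicted a \emph{thermal metal}, in which the conductance of a planar sample grows logarithmically with its size. Read and Ludwig \cite{RL} and Chalker et al.~\cite{Chalker} gave analytic and numerical arguments that models with a connected target have no insulating phase at all. We know of no proof that the conductance is unbounded, in this or any other two-dimensional quantum network with independent disorder.

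We give such a proof for the sigma model with target $\SOSp(2|2)/\rmU(1|1)$ and coupling $\alpha$, and for the network with $N=2\alpha$ real channels per directed edge. If $g(L)$ is the mean conductance of the square annulus of radii $L$ and $2L$, then for every $\alpha>0$, and so for every $N\ge1$,
$$\frac{g(1)+\dots+g(L)}{L}\longrightarrow\infty\qquad(L\to\infty);$$
this is Theorem \ref{Metal}. We also show in Theorem \ref{Ohm} that on every graph the mean conductance is at least $2/(\log\Gamma)''(\alpha)$ times that of the same graph made of unit resistors. In dimension $d\ge3$ this gives growth of order at least $L^{d-2}$, even for one channel. Both results concern mean conductances at zero energy. We obtain neither the logarithmic rate nor divergence without the average over sizes.

Most rigorous work on hyperbolic supersymmetric targets concerns the space $H^{2|2}$, see the survey \cite{BH}. That model is ordered at weak coupling for $d\ge3$ \cite{DSZ}, and its correlations decay in the plane \cite{KP}. For spherical targets, exponential decay in the plane was recently proved in \cite{OpenAI} and \cite{DHY}. Our reduction to a classical random walk has two predecessors: the one for class C networks \cite{GLR}, \cite{BCC}, and the one for $H^{2|2}$ by Sabot and Tarr\`es \cite{ST}. The walk that occurs here was studied by Sabot \cite{Sabot1}, \cite{Sabot2} by means of a time reversal symmetry. Theorem \ref{Ohm} is close in spirit to his use of flows, and the untwisted case of Lemma \ref{Doob} is related to that symmetry and to an identity of Perrel and Sabot \cite{PS}. The idea of exploiting the convergence of a subadditive quantity is familiar from homogenization \cite{AKM}.

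Section 2 defines the two models, and Section 3 reduces them to the random walk. In Section 4 we introduce a resistivity which converges as the scale grows. Its limit must be zero if the walk makes large loops, and a change of measure produces such loops if the conductance stays bounded.

\section{The Models}

All graphs in Sections 2 and 3 are finite, connected and simple. An edge $\{i,j\}$ gives two directed edges $ij$ and $ji$. The vertices are divided into a non-empty set $B$ of \emph{terminals} and its complement $U$. When we speak of a conductance, $B$ is the disjoint union of two non-empty sets $A$ and $A'$.

\subsection{The Sigma Model}

The superspace $M=\SOSp(2|2)/\rmU(1|1)$ has dimension $2|2$, and $M_{\rm red}$ is the hyperbolic plane. By the isomorphism $\mathfrak{osp}(2|2)\cong\mathfrak{su}(1,1|1)$, it is the supermanifold of positive lines in $\C^{2|1}$ for the form
$$\langle Z,Z'\rangle=\bar Z_0Z_1'+\bar Z_1Z_0'-\bar Z_2Z_2'.$$
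We use the global horospherical coordinates $m>0$, $s\in\R$ and $\xi,\bar\xi$ (odd) given by the unit vectors $Z=\sqrt m\,\big(1,\ \frac1{2m}-is+\frac12\bar\xi\xi,\ \xi\big)$. Then $\langle Z_i,Z_j\rangle=\sqrt{m_im_j}\,q_{ij}$ with
\begin{equation}\label{kernel}
q_{ij}=\frac1{2m_i}+\frac1{2m_j}+i(s_i-s_j)+\frac12\bar\xi_i\xi_i+\frac12\bar\xi_j\xi_j-\bar\xi_i\xi_j.
\end{equation}
The invariant volume is $dZ=(2\pi m)^{-1}dm\,ds\,D(\xi,\bar\xi)$, normalized by $\int D(\xi,\bar\xi)\,e^{-\bar\xi\xi}=1$. The function $\langle Z,Z'\rangle\langle Z',Z\rangle$ is invariant. It reduces to $\cosh^2(\rho/2)$, where $\rho$ is the distance in curvature $-1$.

Fix the spins on $A$ at the point $(1,0)$ of $M_{\rm red}$ and those on $A'$ at the point $(1,s)$. The \emph{sigma model} with coupling $\alpha$ has the partition function
\begin{equation}\label{partition}
\mathcal Z(s)=\int\prod_{i\in U}dZ_i\prod_{ij}\langle Z_i,Z_j\rangle^{-\alpha},
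\end{equation}
the last product running over directed edges. Its \emph{stiffness} is $-\mathcal Z''(0)$.

The integral converges absolutely for $\alpha>1$. Indeed, expand it in the odd variables $\sqrt{m_i}\,\xi_i$ and $\sqrt{m_i}\,\bar\xi_i$. The coefficients of the nilpotent part of $\langle Z_i,Z_j\rangle$ are bounded by the real part of its reduction. Hence the integrand is at most a constant times $\prod_{\{i,j\}}\cosh^{-2\alpha}(\rho_{ij}/2)$, relative to hyperbolic area. Formula (\ref{sigmaformula}) below continues $\mathcal Z$ analytically to all $\alpha>0$.

\subsection{The Quantum Network}

Let $N\ge1$ and attach a copy of $\R^N$ to each directed edge. For a wave $\psi=(\psi_e)$, let $\psi_i^{\rm in}$ and $\psi_i^{\rm out}$ be its components on the edges entering and leaving $i$. Choose independent Haar distributed matrices $S_i\in{\rm O}(N\deg i)$ for $i\in U$. Given the components on the edges leaving $B$, the equations
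\begin{equation}\label{scatter}
\psi_i^{\rm out}=S_i\psi_i^{\rm in},\qquad i\in U,
\end{equation}
almost surely have a unique solution, as we shall see. Its components on the edges entering $B$ define the scattering matrix. The \emph{Landauer conductance} $\mathcal T$ is the sum of the squares of the entries of this matrix which lead from $A$ to $A'$.

\section{Dirichlet Environments}

\subsection{Excursions}

An \emph{environment} is a family of positive numbers $t_{ij}$ on the directed edges. We put $t_i=\sum_jt_{ij}$ and $p_{ij}=t_{ij}/t_i$, and consider the random walk with transition probabilities $p_{ij}$, stopped on $B$. A function $h$ is \emph{harmonic} at $i$ if $h_i=\sum_jp_{ij}h_j$. Under $\Pp$ the $t_{ij}$ are independent, with density $t^{\alpha-1}e^{-t}/\Gamma(\alpha)$. The vectors $(p_{ij})_j$ are then independent and Dirichlet distributed.

For a path $\gamma=(x_0,\dots,x_n)$, let $p(\gamma)$ be the product of the $p_{ij}$ along it and let $w(\gamma)=t_{x_0}p(\gamma)$ be its \emph{weight}. We call $\gamma$ an \emph{excursion} if $n\ge1$, $x_0,x_n\in B$ and all other vertices lie in $U$. Let $T$ be the total weight of the excursions from $A$ to $A'$, and $T'$ that of the excursions from $A'$ to $A$.

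\begin{Def}
The \emph{conductance} between $A$ and $A'$ is $g=2\,\E T$.
\end{Def}

Suppose that neither endpoint of $\gamma$ occurs among $x_1,\dots,x_{n-1}$. Let $n_e$ count the uses of the directed edge $e$, and $n_i$ the occurrences of $i$ among $x_1,\dots,x_{n-1}$. The moments of the Dirichlet distribution give
\begin{equation}\label{reversal}
\E\,w(\gamma)=\prod_e(\alpha)_{n_e}\Big/\prod_i(\alpha\deg i)_{n_i},\qquad(a)_n=a(a+1)\cdots(a+n-1).
\end{equation}
This does not change when $\gamma$ is reversed. In particular $\E T=\E T'$.

\subsection{Loops}

A \emph{loop} is a closed path with a marked starting point. A loop $\gamma$ of length $n$ has mass $\mu(\gamma)=p(\gamma)/n$. For $U'\subset U$ and a set of vertices $\eta$, let $F_{U'}(\eta)$ be the exponential of the total mass of the loops in $U'$ which meet $\eta$.

A \emph{form} is a function $\sigma$ on directed edges with $\sigma_{ji}=-\sigma_{ij}$, for example $(\nabla f)_{ij}=f_j-f_i$. We write $\sigma(\gamma)$ for its sum along $\gamma$. Put $P^\sigma=(p_{ij}e^{\sigma_{ij}})_{i,j\in U}$ and $P=P^0$, and let
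$$D_{U'}(\sigma)=\det(I-P^\sigma)_{U'}\big/\det(I-P)_{U'}$$
be the quotient of the principal minors. We use three known formulas. Suppose that $P^{{\rm Re}\,\sigma}$ has spectral radius less than one. Then
\begin{equation}\label{logdet}
\det(I-P^\sigma)_{U'}=\exp\Big(-\sum_{\gamma\subset U'}\mu(\gamma)e^{\sigma(\gamma)}\Big),
\end{equation}
and summing over the paths $\gamma$ in $U'$ with a given loop erasure $\eta$ gives
\begin{equation}\label{erasure}
\sum_\gamma p(\gamma)e^{\sigma(\gamma)}=p(\eta)e^{\sigma(\eta)}F_{U'}(\eta)\,\frac{D_{U'\setminus\eta}(\sigma)}{D_{U'}(\sigma)},
\end{equation}
see \cite{LL}, Chapter 9. For every $\sigma$ we have Forman's formula \cite{Forman}
\begin{equation}\label{forman}
D_{U'}(\sigma)=\sum_{\mathcal C}F_{U'}(\mathcal C)\prod_{C\in\mathcal C}p(C)\big(1-e^{\sigma(C)}\big).
\end{equation}
Here $\mathcal C$ runs over all families of disjoint oriented simple cycles in $U'$, including the empty one. It follows by expanding the determinant in its rows and applying the matrix-tree theorem outside $\mathcal C$.

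\subsection{Doob Transforms}

For a real form $\sigma$, let $\Omega_\sigma$ be the set of environments for which $P^\sigma$ has spectral radius less than one. On $\Omega_\sigma$ let $h_i$ be the expectation of $e^{\sigma(\gamma)}$, where $\gamma$ is the walk from $i$ to $B$; thus $h=1$ on $B$. Define
$$t^\sigma_{ij}=t_{ij}e^{\sigma_{ij}}h_j/h_i.$$
Then $t_i^\sigma=t_i$ for $i\in U$.

\begin{Lemma}\label{Doob}
Let the $t_e$ be independent Gamma variables whose shapes satisfy $\sum_j\alpha_{ij}=\sum_j\alpha_{ji}$ at every vertex. Then for all measurable $\Phi\ge0$,
$$\E\big[1_{\Omega_{-\sigma}}\Phi(t)\big]=e^{\sum_e\alpha_e\sigma_e}\,\E\Big[1_{\Omega_\sigma}\frac{\Phi(t^\sigma)}{D_U(\sigma)}\exp\Big(-\sum_\gamma w(\gamma)\big(e^{\sigma(\gamma)}-1\big)\Big)\Big],$$
where $e$ runs over the directed edges and $\gamma$ over the excursions.
\end{Lemma}

\begin{proof}
The matrix $P^{-\sigma}$ of $t^\sigma$ is conjugate to the matrix $P$ of $t$, and the function attached to $t^\sigma$ and $-\sigma$ is $1/h$. So $t\mapsto t^\sigma$ is a diffeomorphism from $\Omega_\sigma$ onto $\Omega_{-\sigma}$.

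In the coordinates $y=\log t$ the map is $y\mapsto y+\sigma+\nabla u(y)$, with $u=\log h\in\R^U$. Its Jacobian is $\det(I+\nabla\circ du)=\det(I+du\circ\nabla)$. Let $H=(\delta_{ij}t_i-t_{ij})_{i,j\in U}$, and let $H'$ be the same matrix for $t^\sigma$. Differentiating $t_i^\sigma=t_i$ in the direction $\nabla f$, where $f$ vanishes on $B$, gives $H'(f+du(\nabla f))=Hf$. Hence the Jacobian is $\det H/\det H'=D_U(\sigma)^{-1}$.

The density of $y$ is proportional to $\prod_et_e^{\alpha_e}e^{-t_e}$. The hypothesis gives $\sum_e\alpha_e(\nabla u)_e=0$. Finally,
$$\sum_e(t_e^\sigma-t_e)=\sum_{a\in B}\sum_jt_{aj}\big(e^{\sigma_{aj}}h_j-1\big)=\sum_\gamma w(\gamma)\big(e^{\sigma(\gamma)}-1\big).\qedhere$$
\end{proof}

The first consequence is an inequality of Cram\'er--Rao type.

\begin{Cor}\label{CR}
We have $\E(T-T')^2=g$. If $X$ is square integrable and $X(t^\sigma)=X(t)+\varepsilon$ for $\sigma=\varepsilon\nabla1_{A'}$ and all real $\varepsilon$, then $g\ge1/\Var X$.
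\end{Cor}

\begin{proof}
These forms vanish on the edges inside $U$. So $\Omega_{\pm\sigma}$ contains all environments, $D_U(\sigma)=1$, and
$$\E\,\Phi(t)=\E\big[\Phi(t^\sigma)\exp\big(-T(e^\varepsilon-1)-T'(e^{-\varepsilon}-1)\big)\big].$$
We may differentiate at $\varepsilon=0$, because $T+T'\le\sum_{a\in B}t_a$ has an exponential moment. For $\Phi=1$ the second derivative gives $\E(T-T')^2=\E(T+T')=g$. For $\Phi=X$ the first derivative gives $\E[X(T-T')]=1$. Since $T-T'$ has mean zero, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Reduction of the Two Models}

\begin{Thm}\label{SigmaRed}
For $\alpha>1$,
\begin{equation}\label{sigmaformula}
\mathcal Z(s)=\E\,e^{is(T-T')}.
\end{equation}
In particular the stiffness of the sigma model is $g$.
\end{Thm}

\begin{proof}
Insert $q_{ij}^{-\alpha}=\Gamma(\alpha)^{-1}\int_0^\infty c_{ij}^{\alpha-1}e^{-c_{ij}q_{ij}}dc_{ij}$ into (\ref{partition}). Write $c_i^{\rm out}=\sum_jc_{ij}$ and $c_i^{\rm in}=\sum_jc_{ji}$. By (\ref{kernel}), the odd variables give the determinant of
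$$\Big(\tfrac12\delta_{ij}(c_i^{\rm out}+c_i^{\rm in})-c_{ij}\Big)_{i,j\in U},$$
and the variables $s_i$ give $\prod_{i\in U}\delta(c_i^{\rm out}-c_i^{\rm in})$. Fourier inversion applies here: for fixed $m$ the integrand in $c$, extended by zero, is continuous and decays exponentially, and the integral over the $s_i$ converges absolutely.

Now substitute $c_{ij}=m_it_{ij}$, with $m=1$ on $B$. On the support of the delta functions the determinant is $\det H\prod_{i\in U}m_i$, with $H$ as in the proof of Lemma \ref{Doob}. The real part of the exponent is $-\sum_et_e$, and the powers of $m_i$ cancel. We obtain
$$\mathcal Z(s)=\E\int_{m>0}\exp\Big(is\sum_{a\in A'}(c_a^{\rm in}-c_a^{\rm out})\Big)\det H\prod_{i\in U}\delta\Big(m_it_i-\sum_jm_jt_{ji}\Big)dm_i.$$
The linear system for $m$ has matrix $H^t$. Its unique solution is positive, and $m_it_{ij}$ is the number of uses of $ij$ by excursions, counted with their weights. So the sum in the exponent is $T-T'$. The last assertion follows from Corollary \ref{CR}.
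\end{proof}

\begin{Thm}\label{NetRed}
For every $N\ge1$ we have $\E\,\mathcal T=g$, where $\alpha=N/2$.
\end{Thm}

\begin{proof}
Fix the input on the edges leaving $B$, and let $\psi$ denote the remaining components. We compare two random maps $\Phi$. The first is $\Phi(\psi)_i^{\rm out}=S_i\psi_i^{\rm in}$. The second is $\Phi(\psi)_i^{\rm out}=|\psi_i^{\rm in}|\,u_i$, with independent uniform unit vectors $u_i$. In both cases we consider the equation $\psi=\Phi(\psi)+\zeta$, where $\zeta$ is an independent centred Gaussian vector with density $\varphi$ and covariance $\varepsilon I$.

For the second map, let $p_{ij}$ be the squared norm of the component of $u_i$ on $ij$. These numbers have the law of the transition probabilities for $\alpha=N/2$. Moreover
$$|\Phi(\psi)_{ij}-\Phi(\psi')_{ij}|^2\le p_{ij}\sum_k|\psi_{ki}-\psi'_{ki}|^2.$$
As the walk is absorbed on $B$, an iterate of $\Phi+\zeta$ is a strict contraction. So the equation has a unique solution, which is continuous in $\zeta$. By the area formula, the solution has the density
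\begin{equation}\label{density}
\E\big[\varphi(\psi-\Phi(\psi))\det(I-d_\psi\Phi)\big].
\end{equation}
No absolute value is needed, since $d_\psi\Phi$ is a real matrix of norm at most one. For the first map, (\ref{density}) is the density of the solution on the event that $I-d\Phi$ is invertible.

The two expressions (\ref{density}) agree for almost all $\psi$. To see this, put $v_i=\psi_i^{\rm in}/|\psi_i^{\rm in}|$; a vertex whose input is identically zero contributes nothing. For the first map put $u_i=S_iv_i$. These vectors are independent and uniform, and $\Phi(\psi)$ is the same function of them for both maps. The derivative at $i$ is $u_iv_i^t$ for the second map and $S_i$ for the first. In an orthonormal basis containing $u_i$, one row of $S_i$ is $v_i^t$. The other rows can be multiplied by independent signs without changing their law given $u_i$. The determinant is affine in each row, so averaging over the signs deletes these rows, which proves the claim.

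It follows that $I-d\Phi$ is almost surely invertible for the first map, and that the two solutions have the same law. Letting $\varepsilon\to0$, we see that the solution of (\ref{scatter}) has the law of the fixed point of the second map. The latter satisfies $|\psi_{ij}|^2=p_{ij}\sum_k|\psi_{ki}|^2$. Thus a unit input on the edge $aj$ sends a mean intensity $\E\pi_j$ into $A'$, where $\pi_j$ is the probability that the walk from $j$ stops in $A'$. Summing over the inputs at $A$ gives $\E\,\mathcal T=N\sum_{a\in A}\sum_{j\sim a}\E\pi_j=2\,\E T$.
\end{proof}

\section{Conductance}

From now on $\alpha>0$ is fixed, and constants $C$ may depend on it.

\subsection{Ohm's Law}

The antisymmetric part of the environment is the form
$$\omega_{ij}=\tfrac12\log(t_{ij}/t_{ji}).$$
Its values on different edges are independent and symmetric, with variance $\frac12(\log\Gamma)''(\alpha)$. For a form $\theta$ we write $\omega(\theta)=\sum_{\{i,j\}}\theta_{ij}\omega_{ij}$. The transform $t\mapsto t^\sigma$ adds $\sigma+\nabla\log h$ to $\omega$.

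\begin{Thm}\label{Ohm}
Let $g_0$ be the effective conductance between $A$ and $A'$ when every edge is a unit resistor. Then
$$g\ge\frac{2}{(\log\Gamma)''(\alpha)}\,g_0\ge(2\alpha-1)\,g_0.$$
\end{Thm}

\begin{proof}
Let $\theta$ be the unit current flow from $A$ to $A'$, so that $\sum_{\{i,j\}}\theta_{ij}^2=1/g_0$. It has no divergence on $U$, and $\log h$ vanishes on $B$. Hence $X=\omega(\theta)$ satisfies the hypothesis of Corollary \ref{CR}. For the second inequality, note that $\sum_{k\ge0}(\alpha+k)^{-2}<(\alpha-\frac12)^{-1}$ when $\alpha>\frac12$.
\end{proof}

\subsection{The Resistivity}

We turn to an environment on $\Z^2$, and measure distances in the maximum norm. Let $\Lambda_L=\{|x|\le L\}$ and $\partial\Lambda_L=\{|x|=L\}$. We denote by $g(L)$ the conductance of the graph $\Lambda_{2L}$ with terminals $\Lambda_L$ and $\partial\Lambda_{2L}$, and put
$$\bar g(L)=\frac1L\sum_{\ell=1}^Lg(\ell).$$

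One may subtract from $X$ in Corollary \ref{CR} any function which the transforms leave invariant. We now do this optimally. Let $Q$ be a \emph{square}, that is, a translate of $[0,n)^2\cap\Z^2$. Its \emph{edges} are $\{y,y+e_1\}$ and $\{y,y+e_2\}$ for $y\in Q$, so disjoint squares carry independent environments. The \emph{invariants} of $Q$ are the following:
\begin{itemize}
\item the products $t_{ij}t_{ji}$, for the edges of $Q$;
\item the sums of $\omega$ around the faces whose four edges belong to $Q$;
\item the totals $t_i$, for the vertices whose four edges belong to $Q$.
\end{itemize}
They generate a $\sigma$-algebra $\G_Q$, which increases with $Q$. Put
$$\omega_Q=\frac1n\sum_{y\in Q}\omega_{y,y+e_1},\qquad X_Q=\omega_Q-\E[\omega_Q\mid\G_Q].$$
We call $r(n)=\E X_Q^2$ the \emph{resistivity} at scale $n$.

\begin{Prop}\label{Resistivity}
We have $g(L)\ge1/r(L)$. The limit $r_\infty=\lim r(n)$ exists, and as $n\to\infty$ the variable $X_Q$ converges in law to a centred Gaussian of variance $r_\infty$.
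\end{Prop}

\begin{proof}
For $Q=(L,0)+[0,L)^2$ we have $\omega_Q=\omega(\theta)$, where $\theta$ is a unit flow from $\Lambda_L$ to $\partial\Lambda_{2L}$. The transforms of Corollary \ref{CR} add a gradient to $\omega$ and preserve $t_{ij}t_{ji}$ and the totals on $U$. So they preserve the invariants of $Q$, and the corollary applies to $X_Q$.

Now let $Q$ have side $n$. Place $\lfloor n/\ell\rfloor^2$ disjoint squares $Q'$ of side $\ell$ in it, and put
$$S=\frac\ell n\sum_{Q'}X_{Q'}+\frac1n\sum_y\omega_{y,y+e_1},$$
where $y$ runs over the uncovered points of $Q$. Then $S-\omega_Q$ is $\G_Q$-measurable, so $X_Q=S-\E[S\mid\G_Q]$. Consequently
\begin{equation}\label{defect}
\E(S-X_Q)^2=\E\big(\E[S\mid\G_Q]^2\big)=\E S^2-r(n).
\end{equation}
For fixed $\ell$ and $n\to\infty$ we have $\E S^2\to r(\ell)$. Hence $\limsup r(n)\le r(\ell)$ for all $\ell$, and the limit exists. By the central limit theorem, $S$ is asymptotically Gaussian with variance $r(\ell)$. The last claim follows from (\ref{defect}) on letting $\ell\to\infty$.
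\end{proof}

\subsection{Loops around an Annulus}

Let $\mm_L$ be the total mass of the loops in $\{L<|x|<6L\}$ with non-zero winding number around the origin.

\begin{Lemma}\label{Harnack}
Let $h$ be positive on $\Lambda_{6L}$ and harmonic on $U'=\Lambda_{6L-1}$. Then $h(x)\ge(1-e^{-\mm_L})h(x')$ for all $x,x'\in\Lambda_L$.
\end{Lemma}

\begin{proof}
By the maximum principle there is a path $\Pi$ from $x'$ to $\partial\Lambda_{6L}$ on which $h\ge h(x')$. It suffices to show that the walk from $x$ leaves $U'$ without meeting $\Pi$ with probability at most $e^{-\mm_L}$.

Compute this probability by (\ref{erasure}), as a sum over the loop erasures $\eta$ of the walk before its last step. Each loop counted in $\mm_L$ meets both $\eta$ and $\Pi$. Therefore $F_{U'\setminus\Pi}(\eta)\le e^{-\mm_L}F_{U'}(\eta)$. With $F_{U'}$ in place of $F_{U'\setminus\Pi}$ the sum is at most one.
\end{proof}

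\begin{Prop}\label{NoGain}
If $\limsup_L\Pp(\mm_L>\frac15)>0$, then $r_\infty=0$.
\end{Prop}

\begin{proof}
We let $L\to\infty$ along a sequence on which $\Pp(\mm_L>\frac15)\ge2c>0$. Let $Q_0=[0,L)^2$, and call its translates by $L\Z^2$ \emph{cells}. Let $Q_1=[-7L,7L)^2$ and $Q_2=[-14L,14L)^2$. Denote by $S_1$ and $S_2$ the sums of $X_Q$ over the cells in $Q_1$ and in $Q_2\setminus Q_1$ respectively. By (\ref{defect}),
\begin{equation}\label{small}
\E\big(\E[S_1+S_2\mid\G_{Q_2}]^2\big)=28^2\big(r(L)-r(28L)\big)\longrightarrow0.
\end{equation}

For $|s|\le\alpha$ we have $\E e^{s\omega_e}=\Gamma(\alpha+\frac s2)\Gamma(\alpha-\frac s2)/\Gamma(\alpha)^2\le e^{Cs^2}$. So for $\lambda$ in a bounded set, $\E e^{\lambda\omega(\theta)}$ stays bounded as $L\to\infty$ whenever $\theta$ is supported in $Q_2$ and $|\theta|\le C/L$. By the inequalities of Jensen and Cauchy--Schwarz, the same holds for $\E e^{\lambda X_Q}$, where $Q$ is a cell.

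\emph{Step 1: $S_1$ is asymptotically independent of $\G_{Q_1}$.} Choose a smooth function $\kappa$ which equals one on $[-8,8]^2$ and is supported in $[-12,12]^2$. Give the face with centre $y$ the value $\kappa(y/L)\,y_2/L$. Let $\theta_e$ be the value to the left of $e$ minus the value to its right. Then $|\theta|\le C/L$. On $Q_1$ the form $\theta$ equals $1/L$ on the edges pointing to the right and vanishes on the vertical edges. Also $\omega(\theta)$ is a linear combination of the sums of $\omega$ around faces of $Q_2$.

Let $Z$ be the part of $\omega(\theta)$ which comes from the edges outside $Q_1$. Then
$$S_1+Z=\omega(\theta)-\sum_{\text{cells }Q\subset Q_1}\E[\omega_Q\mid\G_Q]$$
is $\G_{Q_2}$-measurable, and $(S_2,Z)$ is independent of the environment of $Q_1$. For events $E=E_L\in\G_{Q_1}$ put $\phi(\lambda)=\E[(1_E-\Pp(E))e^{\lambda S_1}]$. Then
$$\phi'(\lambda)\,\E e^{\lambda Z}+\phi(\lambda)\,\E[S_2e^{\lambda Z}]=\E\big[(S_1+S_2)(1_E-\Pp(E))e^{\lambda(S_1+Z)}\big].$$
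By (\ref{small}) the right side tends to zero, uniformly for bounded $\lambda$. Since $\E e^{\lambda Z}\ge1$, we get $|\phi'|\le C'|\phi|+o(1)$ on each bounded interval. As $\phi(0)=0$, Gronwall's lemma gives $\phi(\lambda)\to0$ for every $\lambda$.

\emph{Step 2: the invariants confine $X_{Q_0}$.} The mass of a loop is a function of the invariants, so $\mm_L$ is $\G_{Q_1}$-measurable. Suppose that $t$ and $t'$ have the same invariants on $Q_1$. Then $\omega'-\omega$ is closed on $\Lambda_{6L}$, so $t'_{ij}=t_{ij}h_j/h_i$ there for a positive function $h$. The equations $t'_i=t_i$ say that $h$ is harmonic on $\Lambda_{6L-1}$.

If $\mm_L>\frac15$, then by Lemma \ref{Harnack} the oscillation of $\log h$ on $\Lambda_L$ is less than $2$. Now $X_{Q_0}(t')-X_{Q_0}(t)$ is an average of differences of $\log h$ on $\Lambda_L$. Hence, almost surely,
$$X_{Q_0}\le\E[X_{Q_0}\mid\G_{Q_1}]+2\qquad\text{on }\{\mm_L>\tfrac15\}.$$
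By Chebyshev's inequality there are therefore a constant $a$ and events $E\in\G_{Q_1}$ with $\Pp(E)\ge c$ on which $X_{Q_0}\le a$.

\emph{Step 3.} For fixed $\lambda>0$, the two steps give
$$c\,\E e^{\lambda S_1}-o(1)\le\E[1_Ee^{\lambda S_1}]\le e^{\lambda a}\,\E e^{\lambda(S_1-X_{Q_0})}.$$
The last expectation is at least one, and $X_{Q_0}$ is independent of $S_1-X_{Q_0}$. So $c\,\E e^{\lambda X_{Q_0}}\le e^{\lambda a}+o(1)$. Proposition \ref{Resistivity} and Fatou's lemma yield $c\,e^{r_\infty\lambda^2/2}\le e^{\lambda a}$. As $\lambda$ is arbitrary, $r_\infty=0$.
\end{proof}

\subsection{Winding of Excursions}

In this subsection and the next we work on the graph $\{L\le|x|\le6L\}$, with terminals $B=\partial\Lambda_L\cup\partial\Lambda_{6L}$. From now on $\sigma_{ij}$ is the increment of $\arg(x)/2\pi$ along $ij$. Thus $\sigma(\gamma)$ is the winding number when $\gamma$ is a loop.

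For an excursion $\gamma$ put $R(\gamma)=\max_k|x_k-x_0|$. We call $\gamma$ \emph{short} if $R(\gamma)<L/2$ and \emph{long} otherwise. It is \emph{returning} if both ends lie on the same component of $B$. A short excursion lies in a box which avoids the origin. So it contains no winding loop, and $|\sigma(\gamma)|\le\min(\frac12,CR(\gamma)/L)$. Put
$$W=\sum_\gamma w(\gamma)\min\big(R(\gamma)/L,1\big)^2.$$
The long excursions have total weight at most $4W$.

\begin{Lemma}\label{Flux}
We have $\E W\le C\bar g(L)$.
\end{Lemma}

\begin{proof}
Let $1\le\ell\le L$ and cover $B$ by at most $CL/\ell$ boxes $x+\Lambda_\ell$. An excursion which starts in such a box and has $R\ge3\ell$ reaches $x+\partial\Lambda_{2\ell}$. Stop it there and reverse it. By (\ref{reversal}) this does not change the mean weight.

The reversed path begins with a crossing from $x+\partial\Lambda_{2\ell}$ to $x+\Lambda_\ell$, and ends on its first arrival in $B$. The possible continuations of a given crossing have total probability at most one. So the mean weight of these paths is at most $g(\ell)/2$, and the excursions with $R\ge3\ell$ have mean weight at most $CLg(\ell)/\ell$.

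Now use $\min(R,L)^2\le9+C\sum_{\ell\le L}\ell\,1_{R\ge3\ell}$. All excursions together have mean weight at most $CL$, so the constant term contributes at most $C/L\le C\bar g(L)$.
\end{proof}

If there are few winding loops, the excursions cannot wind much either. An excursion which crosses the annulus may still follow a long spiral, but then the crossings in the other direction follow it backwards. To express this, let $T_+$ be the sum of $w(\gamma)e^{\sigma(\gamma)/4}$ over the excursions from the outer to the inner boundary, and $T_-$ the same sum for the opposite direction.

\begin{Lemma}\label{Winding}
Suppose that $\mm_L\le\frac15$. Then:
\begin{enumerate}
\item For $s\in[-1,1]$ we have $t\in\Omega_{s\sigma}$ and $\frac12\le D_U(s\sigma)\le\frac32$.
\item The sum of $w(\gamma)e^{|\sigma(\gamma)|}$ over the long returning excursions is at most $CW$.
\item $T_+T_-\le CW^2$.
\end{enumerate}
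\end{Lemma}

\begin{proof}
Write $D_{U'}(s)$ for $D_{U'}(s\sigma)$. A simple cycle has winding number $0$ or $\pm1$, and only the latter contribute to (\ref{forman}). For $s\in[-1,1]$ we have $|1-e^{\pm s}|\le2=1-e^{\pm i\pi}$. The coefficients in (\ref{forman}) increase with $U'$. Hence for $U'\subset U$,
\begin{equation}\label{compare}
|D_U(s)-D_{U'}(s)|\le D_U(i\pi)-D_{U'}(i\pi).
\end{equation}

1. By (\ref{logdet}), $D_U(i\pi)\le e^{2\mm_L}\le\frac32$. Taking $U'=\emptyset$ in (\ref{compare}) gives the bounds on $D_U(s)$. The Perron eigenvalue of $P^{s\sigma}$ is continuous in $s$, is less than one at $s=0$, and never equals one. So $t\in\Omega_{s\sigma}$.

2. Let $\eta$ be obtained from a returning excursion $\gamma$ by erasing the loops of its part in $U$, and put $n=\sigma(\gamma)-\sigma(\eta)\in\Z$. Closing $\eta$ along the boundary gives a simple or degenerate closed curve, so $|\sigma(\eta)|\le2$.

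Let $\Pp_\eta$ be the probability proportional to $w$ on the excursions with given $\eta$. By (\ref{erasure}), $\E_\eta e^{sn}=D_{U\setminus\eta}(s)/D_U(s)$ for $s=\pm1$ and $s=i\pi$. So (\ref{compare}) gives
$$|\E_\eta e^{\pm n}-1|\le2D_U(i\pi)\big(1-\E_\eta(-1)^n\big)\le6\,\Pp_\eta(n\ne0).$$
An excursion with $n\ne0$ is long. Summing over $\eta$, we get $\sum_\gamma w(\gamma)(\cosh n-1)\le24W$. The claim follows from $e^{|\sigma(\gamma)|}\le2e^2\cosh n$.

3. Lift the graph to the universal cover of the annulus. This is a strip whose two boundary lines are ordered by the argument. Let $\tilde T(x,y)$ be the weight of the lifted excursions from $x$ to $y$. For $a<a'$ on the outer line and $b<b'$ on the inner line we have Fomin's inequality \cite{Fomin}
\begin{equation}\label{monge}
\tilde T(a,b')\,\tilde T(b,a')\le\tilde T(a,a')\,\tilde T(b,b').
\end{equation}
For completeness we prove it. Let $u$ and $v$ be the probabilities that the walk stops at $b'$ and at $a'$, as functions of the starting point. If (\ref{monge}) fails, there is $\kappa>0$ with $\tilde T(a,b')>\kappa\tilde T(a,a')$ and $\tilde T(b,b')<\kappa\tilde T(b,a')$. Then $u-\kappa v$ is positive at a neighbour of $a$ and negative at a neighbour of $b$. By optional stopping, the first neighbour is joined to $b'$ within $\{u>\kappa v\}$, and the second to $a'$ within $\{u<\kappa v\}$. These paths are disjoint, which is impossible in the strip.

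Divide the cover into the sheets $\{k\le\arg/2\pi<k+1\}$. Consider the excursions from sheet $0$ to sheet $k$. Let $a_k$ be the weight of those going from the outer to the inner line, and $b_k$ that of those going the other way. Let $c_k$ and $c'_k$ be the weights of those returning to the outer and to the inner line. By part 2 we have $c_k,c_k'\le CWe^{-k}$ for $k\ge2$.

Let $k+l=n\ge4$. Sum (\ref{monge}) over $a,a',b,b'$ in the sheets $0,\,2,\,2-l,\,k$ respectively. This gives $a_kb_l\le c_2c'_{n-2}\le CW^2e^{-n}$. Since $\sum a_k$ and $\sum b_l$ are at most $4W$, it follows that
$$\sum_{k+l=n}a_kb_l\le CWe^{-n/2}\sum_{k+l=n}\sqrt{a_kb_l}\le CW^2e^{-n/2}.$$
Finally $T_+T_-\le\sum_{k,l}a_kb_le^{(k+l+2)/4}$, and the terms with $k+l\le3$ contribute at most $CW^2$.
\end{proof}

\subsection{Vortices}

We now force a circulation through the annulus. If the conductance is bounded, the excursions cannot carry it, and winding loops must appear.

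\begin{Prop}\label{Vortex}
For every $K>0$ there are $c>0$ and $L_0$ such that $L\ge L_0$ and $\bar g(L)\le K$ imply $\Pp(\mm_L>\frac15)\ge c$.
\end{Prop}

\begin{proof}
Let $\theta$ be the form which equals $1/L$ on the counterclockwise edges of the cycles $\partial\Lambda_k$, $3L\le k<4L$, and vanishes off these cycles. Let $\Pp^\lambda$ be the law of independent Gamma variables with shapes $\alpha_e=\alpha+\lambda\theta_e$. We fix $\lambda>0$ below, depending only on $K$ and $\alpha$, and take $L\ge4\lambda/\alpha$. The shapes satisfy the hypothesis of Lemma \ref{Doob}, and $\sum_e\alpha_e\sigma_e=2\lambda$. Moreover
\begin{equation}\label{likelihood}
\E\Big(\frac{d\Pp^\lambda}{d\Pp}\Big)^2=\prod_e\frac{\Gamma(\alpha+2\lambda\theta_e)\Gamma(\alpha)}{\Gamma(\alpha+\lambda\theta_e)^2}\le e^{C\lambda^2}.
\end{equation}

Consider the three variables
$$W,\qquad J=\sum_{\gamma\text{ short}}w(\gamma)\sigma(\gamma),\qquad Y=\frac1L\sum_{L\le y_1<6L,\ 0\le y_2<L}\omega_{y,y+e_1}.$$
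The first two depend only on the edges which start within distance $L$ of $B$. The edges in the third do not belong to the cycles above. So all three have the same laws under $\Pp^\lambda$ as under $\Pp$.

The law of $J$ is symmetric, by reflection in an axis, and $Y$ is centred with bounded variance. By Lemma \ref{Flux} there is thus $a=a(K,\alpha)$ such that
$$E_0=\{W\le a,\ J\le0,\ |Y|\le a\}$$
has $\Pp^\lambda(E_0)\ge\frac3{10}$ for all such $\lambda$ and $L$. Put $E=E_0\cap\{\mm_L\le\frac15\}$.

For $f\in\R$ consider the form $\tau=\frac14\sigma+f\,\nabla1_{\partial\Lambda_L}$. It agrees with $\frac14\sigma$ inside $U$, and $\sum_e\alpha_e\tau_e=\lambda/2$. On $E$, Lemma \ref{Winding} gives $t\in\Omega_\tau$ and $D_U(\tau)\le\frac32$. We split the excursions into short ones, long returning ones and crossings, and obtain
$$\sum_\gamma w(\gamma)\big(e^{\tau(\gamma)}-1\big)\le\tfrac14J+CW+e^fT_++e^{-f}T_-.$$
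By part 3 of Lemma \ref{Winding}, the right side is at most $Ca$ for all $f$ in the interval of length one centred at $\frac12\log(T_-/T_+)$.

The variable $Y$ is $\omega$ evaluated on a unit flow from the inner to the outer boundary. Therefore $Y(t^\tau)=Y(t)+y_0-f$, with a constant $y_0$ independent of $t$ and $f$. Apply Lemma \ref{Doob} under $\Pp^\lambda$ to the indicator of $\{|Y-y_0+f|\le a\}$. This gives
$$\Pp^\lambda\big(|Y-y_0+f|\le a\big)\ge\tfrac23e^{\lambda/2}\,\E^\lambda\Big[1_E\exp\Big(-\sum_\gamma w(\gamma)\big(e^{\tau(\gamma)}-1\big)\Big)\Big].$$
Integrating over $f\in\R$, we find
$$2a\ge\tfrac23e^{\lambda/2-Ca}\,\Pp^\lambda(E).$$
Fix $\lambda$ so large that this forces $\Pp^\lambda(E)\le\frac1{10}$. Then $\Pp^\lambda(\mm_L>\frac15)\ge\frac15$. By (\ref{likelihood}) and the Cauchy--Schwarz inequality, $\Pp(\mm_L>\frac15)\ge e^{-C\lambda^2}/25$.
\end{proof}

\subsection{The Thermal Metal}

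\begin{Thm}\label{Metal}
For every $\alpha>0$,
$$\lim_{L\to\infty}\frac1L\sum_{\ell=1}^Lg(\ell)=\infty.$$
Here $g(\ell)$ is the stiffness of the sigma model with target $\SOSp(2|2)/\rmU(1|1)$ and coupling $\alpha$ on the annulus between $\Lambda_\ell$ and $\partial\Lambda_{2\ell}$. For $\alpha=N/2$ it is also the mean Landauer conductance of the network with $N$ channels on this annulus.
\end{Thm}

\begin{proof}
The descriptions of $g(\ell)$ are Theorems \ref{SigmaRed} and \ref{NetRed}. Suppose that $\bar g(L)$ is bounded along a sequence tending to infinity. By Proposition \ref{Vortex}, $\Pp(\mm_L>\frac15)$ is bounded below along this sequence. By Proposition \ref{NoGain}, $r_\infty=0$. Then $g(L)\ge1/r(L)\to\infty$ by Proposition \ref{Resistivity}, and so $\bar g(L)\to\infty$. This is a contradiction.
\end{proof}

\begin{Rem}
The average over sizes enters only through Lemma \ref{Flux}, where short excursions along the boundary have to be controlled. If $\Pp(\mm_L>\frac15)$ does not tend to zero, then Propositions \ref{NoGain} and \ref{Resistivity} give $g(L)\to\infty$ without averaging.
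\end{Rem}

\subsection{Examples}

\subsubsection{A Short Wire}

Take $N=1$ and a path of three edges with its ends as terminals. The two relevant reflection amplitudes are $\tanh x_1$ and $\tanh x_2$, where $x_1$ and $x_2$ are independent with density $(\pi\cosh x)^{-1}$. Then $\mathcal T=\cosh^{-2}(x_1-x_2)$, whose mean is $1-2/\pi\approx0.363$. On the side of the walk, summing over the number of backward steps gives
$$g=\sum_{n\ge0}u_{n+1}(u_n-u_{n+1}),\qquad u_n=4^{-n}\binom{2n}{n}.$$
Theorem \ref{NetRed} says that these two numbers agree. They already exceed the value $1/3$ of Ohm's law.

\subsubsection{Cubes}

Take the cube $[0,L]^d\cap\Z^d$ with two opposite faces as terminals. Then $g_0=(L+1)^{d-1}/L$, and Theorems \ref{NetRed} and \ref{Ohm} give
$$\E\,\mathcal T\ge\frac{2}{(\log\Gamma)''(N/2)}\,L^{d-2}\ge\max\Big(\frac4{\pi^2},\,N-1\Big)L^{d-2}$$
for all $d$, $L$ and $N$. So the network conducts at least like an Ohmic metal in every dimension, for every number of channels. Theorem \ref{Metal} shows that in the plane its conductance exceeds every constant multiple of the Ohmic one.

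\end{document}
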